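\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\Large\bf Uniqueness for the transport equation: the exact relationship between temporal and spatial integrability}
\author{Claude}
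\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all exponents $s,p,r,q\in[1,\infty]$ for which the transport equation on $\mathbb{T}^d$, $d\ge2$, has at most one solution $\rho\in L^s_tL^p_x$ for every divergence-free field $\boldsymbol{u}\in L^{s'}_tL^{p'}_x\cap L^r_tW^{1,q}_x$. For finite $s,p,q$ this happens if and only if $\frac1p+\frac1q\max\{\frac{q'}{p},\frac{r'}{s}\}\le1+\frac1{d-1}$ and $(p,q)\ne(1,d)$. This answers a question of Wu \cite{Wu23} and closes the gap between his examples and the uniqueness theorem of Huysmans \cite{Huy26}. We also determine all such exponents for nonnegative solutions, where the temporal threshold turns out to be different. For $(p,q)=(1,d)$ we construct a continuous field in $C_tW^{1,d}_x$ with two nonnegative solutions in $C_tL^1_x$, as conjectured in \cite{Huy26}.

\noindent{\bf Keywords:} Transport equation; uniqueness; non-uniqueness; temporal intermittency; Lipschitz truncation

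\noindent{\bf MR Subject Classification:} 35A02; 35D30; 35Q49
\end{abstract}

\section{Introduction and main results}

Let $d\ge2$ and $\T=\R^d/\mathbb{Z}^d$. We study the Cauchy problem
\begin{equation}\label{TE}
\partial_t\rho+\bu\cdot\nabla\rho=0\ \text{ in }(0,T)\times\T,\qquad\rho(0)=\rho_0\in L^1(\T),
\end{equation}
for a divergence-free field $\bu$. A \emph{weak solution} is a function $\rho$ with $\rho,\rho\bu\in L^1_{t,x}$ such that $\iint\rho(\partial_t\phi+\bu\cdot\nabla\phi)=-\int\rho_0\phi(0)$ for all smooth $\phi$ with $\phi(T)=0$. Given $s,p,r,q\in[1,\infty]$, we work in the class
\begin{equation}\label{class}
\rho\in L^s_tL^p_x,\qquad\bu\in L^{s'}_tL^{p'}_x\cap L^r_tW^{1,q}_x.
\end{equation}
We say that \emph{uniqueness holds} in this class if, for every such $\bu$ and every $\rho_0$, there is at most one such weak solution. A solution is \emph{Lagrangian} if $\rho(t,X_t(x))=\rho_0(x)$ a.e., where $X$ is the regular Lagrangian flow of $\bu$. Primes denote conjugate exponents; in particular $d'=\frac{d}{d-1}$.

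The theory of DiPerna and Lions \cite{DL89} gives uniqueness when $\frac1p+\frac1q\le1$ and $\frac1s+\frac1r\le1$. Counterexamples with Sobolev fields were first found by Modena and Sz\'ekelyhidi \cite{MS18,MS19}, and Modena and Sattig \cite{MS20} extended them to $\frac1p+\frac1q>1+\frac1d$. For nonnegative solutions, uniqueness was proved by Caravenna and Crippa \cite{CC21} for $q>d$, and by Bru\`e, Colombo and De Lellis \cite{BCD21} for $s=\infty$ and $\frac1q+\frac1{d'p}<1$. Bru\`e, Colombo and Kumar \cite{BCK24} showed that it fails, even for $s=r=\infty$, when $\frac1q+\frac1{d'p}>1$.

The time exponents matter as well. Cheskidov and Luo \cite{CL21,CL22} obtained non-uniqueness for $r=1$ and all finite $s,p,q$. Wu \cite{Wu23}, who writes $\tilde s,\tilde p$ for $r,q$, made this quantitative: for finite $s,p,q$ and $r<s'$, uniqueness fails if
\begin{equation}\label{Wu}
\frac1p+\frac{r'}{sq}>1+\frac1{d-1}.
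\end{equation}
He asked for the function of the four exponents that separates uniqueness from non-uniqueness.

Very recently, Colombo and Sorella \cite{CS26} and Huysmans \cite{Huy26} independently proved uniqueness of signed solutions under the spatial condition
\begin{equation}\label{S}
\frac1q+\frac1{d'p}\le1,\qquad(p,q)\ne(1,d).
\end{equation}
The result of \cite{CS26} covers $s=\infty$, and that of \cite{Huy26} covers
\begin{equation}\label{H}
\frac1r+\frac1{d's}\le1.
\end{equation}
Conditions \eqref{Wu} and \eqref{H} are complementary only when equality holds in \eqref{S}. For all other spatial exponents satisfying \eqref{S} with $q<\infty$, an open set of time exponents remained undecided. Our main theorem settles every case.

\begin{theorem}\label{thm1}
Let $d\ge2$, $s,p,r,q\in[1,\infty]$, and $\theta:=q\big(1-\frac1{d'p}\big)\in(0,\infty]$. Uniqueness holds in the class \eqref{class} if and only if \eqref{S} holds and
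\begin{equation}\label{T}
\frac1r+\frac1{\theta d's}\le1.
\end{equation}
Under these two conditions, every weak solution $\rho\in L^s_tL^p_x$ with $\bu\in L^r_tW^{1,q}_x$ is Lagrangian, whether or not $\bu\in L^{s'}_tL^{p'}_x$.
\end{theorem}

\begin{remark}
The inequality in \eqref{S} says that $\theta\ge1$, and \eqref{H} is \eqref{T} with $\theta$ replaced by $1$. For finite $s,p,q$, condition \eqref{T} is the negation of \eqref{Wu}. The answer to Wu's question is therefore
\[
\text{uniqueness}\iff\frac1p+\frac1q\max\Big\{\frac{q'}p,\frac{r'}s\Big\}\le1+\frac1{d-1}\ \text{ and }\ (p,q)\ne(1,d).
\]
For example, solutions in $L^1_{t,x}$ are unique exactly when $q>d$ and $\frac1r+\frac{d-1}q\le1$, whereas \eqref{H} requires $r\ge d$.
\end{remark}

\begin{remark}
Consider a weak solution of the two-dimensional Euler equations in vorticity form, with vorticity in $L^s_tL^p_x$ and $\frac32\le p<\infty$. Theorem~\ref{thm1} with $(r,q)=(s,p)$ shows that the vorticity is Lagrangian if $\frac1s+\frac1{2p}\le1$. The case $s=p=\frac32$ is due to \cite{Huy26}.
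\end{remark}

By \cite{BCK24,CS26,Huy26}, the sign of the solution does not affect the spatial threshold. It does affect the temporal one. When \eqref{S} holds, $q<d$ forces $p>1$, and we set
\[
\kappa:=p'\Big(\frac1q-\frac1d\Big)\ \text{ if }q<d,\qquad\kappa:=0\ \text{ if }q\ge d.
\]

\begin{theorem}\label{thm2}
Let $d\ge2$ and $s,p,r,q\in[1,\infty]$. Uniqueness holds among nonnegative solutions in the class \eqref{class} if and only if \eqref{S} holds and
\begin{equation}\label{Tplus}
\frac1r+\frac\kappa s\le1.
\end{equation}
\end{theorem}

\begin{remark}
One checks that $\kappa=\frac1{d'}$ if $\theta=1$, and $\kappa<\frac1{\theta d'}$ if $1<\theta<\infty$. In the latter case there is thus an open set of time exponents for which nonnegative solutions are unique and signed solutions are not.
\end{remark}

In both theorems the pair $(p,q)=(1,d)$ is excluded by the following example.

\begin{theorem}\label{thm3}
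Let $d\ge2$ and $0<t_1<t_2<T$. There exist a divergence-free field $\bu\in C([0,T];W^{1,d}(\T))\cap C([0,T]\times\T)$ and a non-constant weak solution $0\le\rho\in C([0,T];L^1(\T))$ such that $\rho(t)\equiv1$ for $t\notin[t_1,t_2]$.
\end{theorem}

\begin{remark}
Applied to $\rho-1$, this proves \cite[Conjecture 1.4]{Huy26}, with the additional property that $\bu$ is continuous. Huysmans suggested using the failure of the embedding of $W^{1,d}$ into $L^\infty$, as we do. It is also indicated in \cite[Remark 1.2]{CS26} that the method of \cite{BCK24} can be adapted to give an example with $\bu\in L^\infty_tW^{1,d}_x$ and $\rho\in L^\infty_tL^1_x$.
\end{remark}

\subsection{Ideas of the proof}
\begin{itemize}
\item For uniqueness we use two ideas of Huysmans \cite{Huy26}: the field is averaged over balls that carry a fixed mass of the solution, and the test function is built from those spheres which the averaged field distorts little. The new point is that only a part of the field has to be averaged. We first split off a Lipschitz truncation of $\bu(t)$ at the level $\|\bu(t)\|_{W^{1,q}}\|\rho(t)\|_p^{1/(\theta d')}$. This part is transported exactly, and the time integrability of the level is precisely \eqref{T}. We then show that along a.e.\ trajectory the increments of $\rho$ are bounded by the $d'$-th power of the increments of an absolutely continuous function. Since $d'>1$, they vanish.

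\item For non-uniqueness we iterate on exact solutions that jump at finitely many times, replacing each jump by an explicit motion and a few weaker jumps. For signed solutions the motion is a short shear along thin tubes, a variant of the Mikado flows of \cite{MS18} with the temporal concentration of \cite{CL21}. This reproves Wu's theorem and extends it to $p=\infty$. For nonnegative solutions we concentrate the mass, translate it and spread it again, a mechanism from \cite{Kum24,BCK24}. In the range $\frac1q+\frac1{d'p}>1$ we quote \cite{BCK24}.
\end{itemize}

\subsection{Notations}
\begin{itemize}
\item Functions on $\T$ are identified with periodic functions on $\R^d$, and $B_l(x)$ is a Euclidean ball. We write $f_B=\fint_Bf$ and $\|\cdot\|_c$ for the norm of $L^c(\T)$. The spatial maximal function is $Mf(x)=\sup_{l>0}\fint_{B_l(x)}|f|$.
\item For a solution $\rho$ we put $\bar\rho:=1+|\rho|$ and $\omega:=(M\bar\rho)^{1/d'}\ge1$. In the class \eqref{class} we also put $A(t):=\|\bar\rho(t)\|_p$ and $D(t):=1+\|\bu(t)\|_{W^{1,q}}$, so that $A\in L^s$ and $D\in L^r$.
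\item For a signed measure $\nu$ of total mass zero, $|\nu|_*:=\sup\{\int\phi\dd\nu:\operatorname{Lip}\phi\le1\}$.
\item Unless stated otherwise, $C$ and the constants in $\lesssim$ depend only on $d$ and the exponents.
\end{itemize}

\paragraph{Overview of the paper.} In Sec.~\ref{sec-main} we state two main propositions and deduce Theorems~\ref{thm1} and \ref{thm3}. Sec.~\ref{sec-tools} contains the tools. The propositions are proved in Sec.~\ref{sec-test} and Sec.~\ref{sec-jump}, and Theorem~\ref{thm2} in Sec.~\ref{sec-positive}.

\section{Main Propositions and Proofs of Theorems~\ref{thm1} and \ref{thm3}}\label{sec-main}

\subsection{Uniqueness}

The positive half of Theorem~\ref{thm1} comes from the following criterion. Its case $\bv=0$ corresponds to \cite[Theorem 1.3]{Huy26}. The fields $\bv$ and $\bw$ need not be divergence-free.

\begin{theorem}\label{thm-crit}
Let $\bu\in L^1_tW^{1,1}_x$ be divergence-free and let $\rho$ be a weak solution of \eqref{TE}. Suppose that
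\begin{equation}\label{split}
\bu=\bv+\bw,\qquad\bv\in L^1_tW^{1,\infty}_x,\qquad\omega|\nabla\bw|\in L^1_{t,x}.
\end{equation}
Then $\rho$ is Lagrangian.
\end{theorem}

\noindent\textbf{Proof of Theorem~\ref{thm1}, sufficiency.} Assume \eqref{S} and \eqref{T}. Since $X_t$ preserves Lebesgue measure, a Lagrangian solution is determined by $\rho_0$. It is therefore enough to verify \eqref{split}.

If $q=\infty$, take $\bw=0$. If $\theta=1$, then $p>1$ by \eqref{S}, and we take $\bv=0$. H\"older's inequality and the maximal theorem give $\int\omega|\nabla\bu|\dd x\lesssim A^{1/d'}D$, which is integrable in time by \eqref{T}.

Now let $1<\theta<\infty$, so that $1<q<\infty$. By \eqref{T}, the function
\[
\lambda(t):=C_0D(t)A(t)^{1/(\theta d')}
\]
is integrable; here $C_0$ is the constant of Lemma~\ref{lem-trunc}. That lemma gives $\bu=\bv+\bw$ with $\bv\in L^1_tW^{1,\infty}_x$ and $|\nabla\bw|\lesssim N\one_{\{N>\lambda\}}$, where $N=M|\nabla\bu|$. For fixed $t$, the set $S_j=\{N>2^j\lambda\}$ has measure $\lesssim(D/2^j\lambda)^q$. Since $1-\frac1{d'p}=\frac\theta q$, inequality \eqref{Kolm} yields
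\[
\int_{\T}\omega|\nabla\bw|\dd x\lesssim\sum_{j\ge0}2^j\lambda\int_{S_j}\omega\dd x\lesssim\sum_{j\ge0}2^j\lambda A^{1/d'}\Big(\frac{D}{2^j\lambda}\Big)^{\theta}\lesssim\lambda.
\]
Thus \eqref{split} holds. \qed

\medskip
Theorem~\ref{thm-crit} rests on the existence of good test functions near a curve. This is our first main proposition.

\begin{proposition}\label{prop-test}
There is $c_0=c_0(d)>0$ with the following property. Assume the hypotheses of Theorem~\ref{thm-crit}. Let $0<\delta<\frac1{10}$ and $[a,b]\subset[0,T]$, and let $z\colon[a,b]\to\R^d$ be absolutely continuous. Put $B(t):=B_{5\delta}(z(t))$ and
\[
e(t):=\|\nabla\bv(t)\|_\infty+\delta^{-d}\int_{B(t)}\omega|\nabla\bw|\dd x+\delta^{-1}\big|\dot z(t)-\bv(t,z(t))-\bw(t)_{B(t)}\big|.
\]
If $0<E\le c_0$ and $\int_a^be\dd t\le E$, then there is a Lipschitz function $\phi\colon[a,b]\times\T\to[0,1]$ such that $\operatorname{supp}\phi(t)\subset B(t)$, $\phi(a)\ge\frac12$ on $B_\delta(z(a))$, and
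\begin{equation}\label{test}
\int_a^b\int_{\T}\bar\rho\,|\partial_t\phi+\bu\cdot\nabla\phi|\dd x\dd t\lesssim E^{d'}\delta^d.
\end{equation}
\end{proposition}

\noindent\textbf{Proof of Theorem~\ref{thm-crit}.} Let $H:=\omega|\nabla\bw|$, $k(y):=|y|^{1-d}\one_{B_5(0)}(y)$ and $k_\delta:=\delta^{-d}k(\cdot/\delta)$. Take for $z$ a lift of the trajectory $t\mapsto X_t(x)$. For a.e.\ $(t,x)$ the point $z(t)$ is a Lebesgue point of $\bw(t)$, and $\dot z-\bv(t,z)=\bw(t,z)$. Hence \eqref{Poin} and $\omega\ge1$ give
\[
e(t)\lesssim\|\nabla\bv(t)\|_\infty+(H*k_\delta)(t,X_t(x)).
\]
As $\delta\to0$ we have $H*k_\delta\to(\int k)H$ in $L^1_{t,x}$, and $X_t$ preserves measure. So there is a sequence $\delta_n\to0$ along which, for a.e.\ $x$, the right-hand side converges in $L^1(0,T)$. For such $x$, the integrable function
\[
h(t):=C\big(1+\|\nabla\bv(t)\|_\infty+H(t,X_t(x))\big)
\]
has the following property: for any $a<b$, we have $\int_a^be\le\int_a^bh$ when $\delta=\delta_n$ and $n$ is large.

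Let $\mathcal T$ be the full-measure set of times from \eqref{slices}. Fix $t^*\in\mathcal T$ and a countable dense set $\mathcal T_0\subset\mathcal T$ containing $0$ and $t^*$. For a.e.\ $x$ and all $a\in\mathcal T_0$, the point $X_a(x)$ is a Lebesgue point of $\rho(a)$. Fix such an $x$ and write $\sigma(a):=\rho(a,X_a(x))$.

Take $a<b$ in $\mathcal T_0$ with $E:=\int_a^bh$ smaller than a dimensional constant, and let $\phi_n$ be given by Proposition~\ref{prop-test} with $\delta=\delta_n$. Constants are solutions, so \eqref{slices} and \eqref{test} imply
\[
\int\phi_n(b)\ge\int\phi_n(a)-CE^{d'}\delta_n^d\ge\tfrac14|B_{\delta_n}|.
\]
Next apply \eqref{slices} to the solution $\rho-\sigma(a)$, whose modulus is at most $(1+|\sigma(a)|)\bar\rho$. This gives
\[
\Big|\int(\rho(b)-\sigma(a))\phi_n(b)\Big|\le\Big|\int(\rho(a)-\sigma(a))\phi_n(a)\Big|+C(1+|\sigma(a)|)E^{d'}\delta_n^d.
\]
By the Lebesgue point property, the left-hand side equals $|\sigma(b)-\sigma(a)|\int\phi_n(b)+o(\delta_n^d)$, and the first term on the right is $o(\delta_n^d)$. Therefore
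\begin{equation}\label{incr}
|\sigma(b)-\sigma(a)|\lesssim(1+|\sigma(a)|)\Big(\int_a^bh\dd t\Big)^{d'}.
\end{equation}
Partition $[0,t^*]$ by points of $\mathcal T_0$ so that the integrals $E_j$ of $h$ over the subintervals are at most $\epsilon$. Then $\Sigma:=\sum_jE_j^{d'}\le\epsilon^{d'-1}\int_0^Th$. By \eqref{incr}, $1+|\sigma|\le(1+|\sigma(0)|)e^{C\Sigma}$ at all partition points, and hence $|\sigma(t^*)-\sigma(0)|\lesssim(1+|\sigma(0)|)e^{C\Sigma}\Sigma$. Letting $\epsilon\to0$ gives $\rho(t^*,X_{t^*}(x))=\rho_0(x)$. \qed

\subsection{Non-uniqueness}

We treat three cases at once.
\begin{enumerate}[(A)]
\item Condition \eqref{T} fails. Then $s,q<\infty$.
\item Condition \eqref{S} holds and \eqref{Tplus} fails. Then $s<\infty$, $p>1$ and $q<d$.
\item $(s,p,r,q)=(\infty,1,\infty,d)$.
\end{enumerate}

\begin{theorem}\label{thm-non}
Let $0<t_1<t_2<T$. In each of the cases (A), (B), (C) there are a divergence-free field $\bu$ and a non-constant weak solution $\rho$ in the class \eqref{class}, with $\rho_0\equiv1$ and $\rho(t)\equiv1$ for $t\notin[t_1,t_2]$. In cases (B) and (C), $\rho\ge0$. In case (C), moreover, $\rho\in C_tL^1_x$ and $\bu\in C_tW^{1,d}_x\cap C_{t,x}$.
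\end{theorem}

\noindent\textbf{Proof of Theorem~\ref{thm3} and of the necessity in Theorem~\ref{thm1}.} Theorem~\ref{thm3} is case (C). It provides two nonnegative solutions with datum $1$ whenever $(p,q)=(1,d)$, for any $s$ and $r$. If \eqref{T} fails, we use case (A).

Finally, let $\frac1q+\frac1{d'p}>1$, so that $p,q<\infty$. By \cite[Theorem 1.1]{BCK24}, there is a compactly supported divergence-free field $\bu\in C([0,1];W^{1,q}\cap L^{p'}(\R^d))$ admitting two distinct nonnegative solutions in $C([0,1];L^p(\R^d))$ with the same datum. Outside a ball containing the support of $\bu$, both solutions equal the datum. Multiplying them by a cutoff equal to $1$ near this ball, rescaling and periodizing, we obtain two nonnegative solutions in the class \eqref{class}. \qed

\medskip
To prove Theorem~\ref{thm-non} we use the following approximate solutions. A \emph{broken solution} consists of a smooth divergence-free field $\bu$, a bounded function $\rho$ of spatial mean $1$, and finitely many closed time intervals with disjoint interiors, called \emph{windows}. We require that $\bu=0$ on every window, and that $\rho$ be transported by the flow of $\bu$ except at the midpoints $t_I$ of the windows $I$. Thus $\rho$ equals a function $\rho_I^-(x)$ on the first half of $I$ and a function $\rho_I^+(x)$ on the second half, and
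\begin{equation}\label{broken}
\partial_t\rho+\operatorname{div}(\rho\bu)=\sum\nolimits_I(\rho_I^+-\rho_I^-)\,\delta_{t=t_I}.
\end{equation}

Let $0<E,\mu\le1$. In case (A), we say that a jump $(\rho^-,\rho^+)$ has \emph{type} $(E,\mu)$ if $|\rho^+-\rho^-|_*\le E$; here $\mu$ plays no role. In cases (B) and (C), we say so if $\rho^\pm\ge0$ and there is a union $F$ of dyadic cubes $Q$, of a common side length at most $E$, such that
\begin{equation}\label{type}
\rho^+=\rho^-\text{ outside }F,\qquad\int_Q\rho^+=\int_Q\rho^-\text{ for each of these cubes},\qquad\int_F\rho^-\le\mu.
\end{equation}
In every case, $|\rho^+-\rho^-|_*\le\sqrt d\,E$. Our second main proposition replaces one jump by weaker ones.

\begin{proposition}\label{prop-jump}
Let $I$ be a window of a broken solution $(\rho,\bu)$, with a jump of type $(E,\mu)$, and let $0<\eta\le1$. There is a broken solution $(\rho^1,\bu^1)$ on $I$, equal to $(\rho,0)$ near the endpoints of $I$, with at most four windows, all of whose jumps have type $(\eta,\frac23\mu)$. It satisfies $\|\bu^1\|_{L^r(I;W^{1,q})}\le\eta$, and in addition:
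\begin{enumerate}[(i)]
\item in cases (A) and (B), $\|\rho^1-\rho\|_{L^s(I;L^p)}+\|\bu^1\|_{L^{s'}(I;L^{p'})}\lesssim E^{1/2}$;
\item in case (C), $\sup_{t\in I}\|\rho^1(t)-\rho(t)\|_1\le2\mu$, $\sup|\bu^1|\lesssim E/|I|$, and the new windows have length $|I|/5$;
\item in cases (B) and (C), $\rho^1\ge0$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof of Theorem~\ref{thm-non}.} Choose two disjoint windows in $(t_1,t_2)$ and let $\bu^{(0)}=0$. Let $\rho^{(0)}=1+\frac1d\sin(2\pi x_1)$ between the two midpoints, and $\rho^{(0)}=1$ at all other times. Both jumps have type $(1,1)$.

Suppose that $(\rho^{(k)},\bu^{(k)})$ has at most $2\cdot4^k$ windows, with jumps of type $(64^{-k},(2/3)^k)$. Applying Proposition~\ref{prop-jump} in each window with $\eta=64^{-k-1}$ gives $(\rho^{(k+1)},\bu^{(k+1)})$ with the same properties at level $k+1$. In cases (A) and (B),
\[
\|\rho^{(k+1)}-\rho^{(k)}\|_{L^s_tL^p_x}+\|\bu^{(k+1)}-\bu^{(k)}\|_{L^{s'}_tL^{p'}_x\cap L^r_tW^{1,q}_x}\lesssim4^k8^{-k}.
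\]
In case (C) the windows at level $k$ have length comparable to $5^{-k}$. Hence, with a constant depending on the first two windows,
\[
\sup_t\|\rho^{(k+1)}(t)-\rho^{(k)}(t)\|_1\le2(2/3)^k,\qquad\|\bu^{(k+1)}-\bu^{(k)}\|_{C_{t,x}\cap C_tW^{1,d}_x}\lesssim(5/64)^k.
\]
In all cases the sequence converges in the class \eqref{class} to a pair $(\rho,\bu)$, and $\rho^{(k)}\bu^{(k)}\to\rho\bu$ in $L^1_{t,x}$. Tested against $\phi$, the right-hand side of \eqref{broken} is $\lesssim4^k64^{-k}\sup|\nabla\phi|$. So $\rho$ is a weak solution with datum $1$. It equals $\rho^{(0)}$ outside the first two windows, so it is not constant. It is nonnegative in cases (B) and (C).

In case (C), the map $t\mapsto\rho^{(k)}(t)\in L^1$ is continuous apart from finitely many jumps of norm at most $2(2/3)^k$. Its uniform limit is therefore continuous. \qed

\section{Technical tools}\label{sec-tools}

\subsection{Maximal functions and Lipschitz truncation}

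The operator $M$ is bounded on $L^c(\T)$ for $c>1$ and is of weak type $(1,1)$. Hence, for $p\in[1,\infty]$, the norm of $(Mf)^{1/d'}$ in weak $L^{d'p}$ is $\lesssim\|f\|_p^{1/d'}$. As $d'p>1$, every measurable $S\subset\T$ satisfies
\begin{equation}\label{Kolm}
\int_S(Mf)^{1/d'}\dd x\lesssim\|f\|_p^{1/d'}|S|^{1-\frac1{d'p}}.
\end{equation}
If $w\in W^{1,1}(\T)$, $B$ is a ball and $x\in B$ is a Lebesgue point of $w$, then (see \cite[Lemma 7.16]{GT})
\begin{equation}\label{Poin}
|w(x)-w_B|\lesssim\int_B\frac{|\nabla w(y)|}{|x-y|^{d-1}}\dd y.
\end{equation}
Together with the Poincar\'e inequality, this gives, for Lebesgue points $x\ne y$ and $R=|x-y|$,
\begin{equation}\label{Lusin}
|w(x)-w_{B_R(y)}|\lesssim R\,M|\nabla w|(x),\qquad|w(x)-w(y)|\lesssim R\big(M|\nabla w|(x)+M|\nabla w|(y)\big).
\end{equation}
We also use Hedberg's inequality \cite{Hed72}: for $1\le c<d$ and any ball $B$,
\begin{equation}\label{Hed}
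\int_B\frac{|f(x)|}{|x-y|^{d-1}}\dd x\lesssim\|f\|_{L^c(B)}^{c/d}\,Mf(y)^{1-c/d}.
\end{equation}
The next lemma is the classical Lipschitz truncation \cite{AF84}, with a level that depends on time.

\begin{lemma}\label{lem-trunc}
There is $C_0=C_0(d)$ such that the following holds. Let $\bu\in L^1_tW^{1,1}_x$ and $N=M|\nabla\bu|$, and let $0<\lambda\in L^1(0,T)$ satisfy $\lambda(t)\ge C_0\|\bu(t)\|_{W^{1,1}}$. Then $\bu=\bv+\bw$ with $\|\bv(t)\|_{W^{1,\infty}}\lesssim\lambda(t)$ and $|\nabla\bw|\lesssim N\one_{\{N>\lambda\}}$ a.e.
\end{lemma}
\begin{proof}
For $C_0$ large, the set $G_t=\{N(t,\cdot)\le\lambda(t)\}$ has measure at least $\frac12$. By \eqref{Lusin}, $\bu(t)$ is $C\lambda(t)$-Lipschitz on $G_t$, up to a null set. Define $\bv$ componentwise by
\[
v_i(t,x):=\operatorname*{ess\,inf}_{y\in G_t}\big(u_i(t,y)+C\lambda(t)\dist(x,y)\big).
\]
This function is jointly measurable, is $C\lambda(t)$-Lipschitz in $x$, and equals $u_i$ a.e.\ on $G_t$. Since $|G_t|\ge\frac12$, we also have $\|\bv(t)\|_\infty\lesssim\lambda(t)$. Finally, $\nabla\bw=0$ a.e.\ on $G_t$, and $|\nabla\bw|\lesssim|\nabla\bu|+\lambda\lesssim N$ a.e.\ elsewhere.
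\end{proof}

\subsection{Flows and weak solutions}\label{subsec-flows}

Fix a Borel representative of a divergence-free field $\bu\in L^1_tW^{1,1}_x$. By \cite{DL89} it has a regular Lagrangian flow $X$: for a.e.\ $x$, the map $t\mapsto X_t(x)$ is an absolutely continuous integral curve of $\bu$ starting at $x$, and each $X_t$ preserves Lebesgue measure.

Let $\rho$ be a weak solution. Let $\mathcal T$ consist of $0$ and the Lebesgue points in $(0,T)$ of $t\mapsto\rho(t)\in L^1(\T)$, with $\rho(0):=\rho_0$. Since $\rho,\rho\bu\in L^1_{t,x}$, Lipschitz test functions are admissible by mollification. Cutting off in time, we obtain
\begin{equation}\label{slices}
\int\rho(b)\phi(b)-\int\rho(a)\phi(a)=\int_a^b\!\!\int\rho\,(\partial_t\phi+\bu\cdot\nabla\phi)\qquad\text{for }a<b\text{ in }\mathcal T\text{ and Lipschitz }\phi.
\end{equation}

If $\rho\ge0$, Ambrosio's superposition principle \cite[Theorem 3.4]{AC14} provides a finite nonnegative measure $\mathsf P$ on the absolutely continuous integral curves $\gamma$ of $\bu$ such that $\gamma(t)$ has law $\rho(t)\dd x$ for all $t\in\mathcal T$.

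\subsection{Building blocks}

\begin{lemma}\label{lem-block}
Let $\be\in\R^d$ be a unit vector and $\varepsilon>0$. There are smooth divergence-free fields $\bW$ on $\R^d$, with $|\bW|\lesssim1$, of each of the following two kinds.
\begin{enumerate}[(i)]
\item Given a segment $S$ parallel to $\be$: $\bW=\be$ within distance $\varepsilon$ of $S$, $\bW=0$ at distance at least $2\varepsilon$ from $S$, and $|\nabla\bW|\lesssim\varepsilon^{-1}$.
\item Given $\Lambda\ge2$: $\bW=\be$ on $B_\varepsilon(0)$, $\bW=0$ outside $B_{\Lambda\varepsilon}(0)$, and $|\nabla\bW(x)|\lesssim(|x|\log\Lambda)^{-1}$. In particular $\|\nabla\bW\|_{L^d}\lesssim(\log\Lambda)^{-1/d'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose coordinates with $\be=\be_1$ and, in (i), with $S$ on the first axis. Put $\bW=\partial_2(x_2\chi)\be_1-\partial_1(x_2\chi)\be_2$. For (i), let $\chi$ be a cutoff between the two neighbourhoods with $|\nabla^j\chi|\lesssim\varepsilon^{-j}$ for $j=1,2$; note that $|x_2|\le2\varepsilon$ on its support. For (ii), let $\chi(x)=\chi_0\big(\log(|x|/\varepsilon)/\log\Lambda\big)$, where $\chi_0$ is smooth and equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Then $|\nabla^j\chi|\lesssim|x|^{-j}/\log\Lambda$ for $j=1,2$. The bounds follow.
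\end{proof}

\section{Proof of Proposition~\ref{prop-test}}\label{sec-test}

We will fix a large constant $K=K(d)$ and then take $c_0$ small. Until $K$ is fixed, implicit constants do not depend on it. The time variable is often omitted.

\subsection{Construction of the averaged field}

Let $m:=(KE)^{d'}\delta^d$, with $c_0$ so small that $m\le|B_{2\delta}|$. Since $\bar\rho\ge1$, for a.e.\ $t$ and every $x$ there is a unique $\ell(t,x)\in(0,\delta]$ such that
\[
\int_{B_{2\ell(t,x)}(x)}\bar\rho(t,y)\dd y=m.
\]
The function $\ell$ is measurable and periodic in $x$. The inclusion $B_{2\ell(x)}(x)\subset B_{2\ell(x)+|x-y|}(y)$ has two consequences. First, $\ell$ is $\frac12$-Lipschitz in $x$. Writing $B^y$ for the closed ball of centre $y$ and radius $2\ell(y)$, we deduce that
\begin{equation}\label{swap}
|x-y|<\ell(x)\quad\Longrightarrow\quad x\in B^y\ \text{ and }\ \ell(y)\le\tfrac32\ell(x).
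\end{equation}
Second, $M\bar\rho(y)\gtrsim m(\ell(x)+|x-y|)^{-d}$, that is,
\begin{equation}\label{kernel}
(\ell(x)+|x-y|)^{1-d}\lesssim m^{-1/d'}\omega(y)=\frac{\delta^{1-d}}{KE}\,\omega(y)\qquad\text{for all }x,y.
\end{equation}

We average only the rough part of the field, and define
\[
\bar\bw(x):=\fint_{B_{\ell(x)}(x)}\bw,\qquad\bar\bu:=\bv+\bar\bw,\qquad\beta(x):=2\fint_{B_{\ell(x)}(x)}|\nabla\bw|.
\]
The map $(x,l)\mapsto\fint_{B_l(x)}\bw$ is $C^1$ for $l>0$, and its derivatives in $x$ and in $l$ are each bounded by $\fint_{B_l(x)}|\nabla\bw|$. Hence, for a.e.\ $t$, the function $\beta$ is continuous in $x$, the field $\bar\bu$ is Lipschitz in $x$, and
\begin{equation}\label{grad}
|\nabla\bar\bu|\le\|\nabla\bv\|_\infty+\beta.
\end{equation}

\begin{lemma}\label{lem-avg}
For a.e.\ $t\in[a,b]$,
\begin{align}
\int_{B(t)}\ell^{1-d}|\nabla\bw|\dd y&\lesssim\frac{\delta e(t)}{KE},\label{avg1}\\
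\sup_{x\in B_{4\delta}(z(t))}|\bar\bu(x)-\dot z(t)|&\le\Big(5+\frac C{KE}\Big)\delta e(t),\label{avg2}\\
\int_{B_{4\delta}(z(t))}\bar\rho\,|\bu-\bar\bu|\dd x&\lesssim(KE)^{d'-1}\delta^{d+1}e(t).\label{avg3}
\end{align}
\end{lemma}
\begin{proof}
Estimate \eqref{avg1} follows from \eqref{kernel} with $x=y$. For $x\in B_{4\delta}(z)$ we have $B_{\ell(x)}(x)\subset B(t)$. Averaging \eqref{Poin} over this small ball and using \eqref{kernel}, we get
\[
|\bar\bw(x)-\bw_{B(t)}|\lesssim\int_{B(t)}\frac{|\nabla\bw(y)|}{(\ell(x)+|x-y|)^{d-1}}\dd y\lesssim\frac{\delta e(t)}{KE}.
\]
Also $|\bv(x)-\bv(z)|\le4\delta e(t)$ and $|\bv(z)+\bw_{B(t)}-\dot z|\le\delta e(t)$. This proves \eqref{avg2}.

For \eqref{avg3}, apply \eqref{Poin} on $B_{\ell(x)}(x)$, then \eqref{swap} and Fubini's theorem, and then \eqref{Hed} with $c=1$:
\[
\int_{B_{4\delta}(z)}\bar\rho\,|\bw-\bar\bw|\dd x\lesssim\int_{B(t)}|\nabla\bw(y)|\int_{B^y}\frac{\bar\rho(x)}{|x-y|^{d-1}}\dd x\dd y\lesssim m^{1/d}\int_{B(t)}\omega|\nabla\bw|\dd y.
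\]
Since $m^{1/d}=(KE)^{d'-1}\delta$, the claim follows.
\end{proof}

\subsection{Estimates on the transported spheres}

The Lipschitz norm of $\bar\bu(t)$ need not be integrable, so we discard a few times. Let $\mathcal G$ be the set of $t\in[a,b]$ for which $\|\bar\bu(t)\|_\infty+\|\nabla\bv(t)\|_\infty+\|\beta(t)\|_\infty\le n$. We take $n$ so large that
\begin{equation}\label{badtimes}
\int_{[a,b]\setminus\mathcal G}|\dot z|\dd t\le\frac\delta2,\qquad\int_{[a,b]\setminus\mathcal G}\int_{\T}\bar\rho\,|\bu|\dd x\dd t\le E^{d'}\delta^{d+1}.
\end{equation}
Let $Y_t$ be the flow on $\R^d$ of $\one_{\mathcal G}(t)\bar\bu$, with $Y_a=\operatorname{Id}$. Both $Y$ and its spatial inverse are Lipschitz in $(t,x)$. For $K$ large and $c_0$ small, the time integral of the right-hand side of \eqref{avg2} is at most $(5c_0+C/K)\delta\le\delta/2$. By \eqref{badtimes} and a continuity argument,
\begin{equation}\label{confine}
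|x-z(a)|\le2\delta\quad\Longrightarrow\quad|Y_t(x)-z(t)|\le3\delta\ \text{ for all }t\in[a,b].
\end{equation}

Define $\psi(t,x):=|Y_t^{-1}(x)-z(a)|$. Its level sets are the transported spheres. For $\varrho\ge0$ put
\[
\Gamma(t,\varrho):=\int_{[a,t]\cap\mathcal G}\Big(\|\nabla\bv(\tau)\|_\infty+\max_{\{\psi(\tau,\cdot)=\varrho\}}\beta(\tau,\cdot)\Big)\dd\tau.
\]
This function is continuous in $\varrho$, and Lipschitz and nondecreasing in $t$. Apply Gr\"onwall's inequality and \eqref{grad} to the backward trajectories from $x$ and $x'$, and let $x'\to x$. By the continuity of $\beta$ and dominated convergence,
\begin{equation}\label{liploc}
\limsup_{x'\to x}\frac{|\psi(t,x')-\psi(t,x)|}{|x'-x|}\le e^{\Gamma(t,\psi(t,x))}.
\end{equation}
Consequently, for $t\le t'$ in $[a,b]$, the function
\[
\Psi_{t'}(t,x):=\int_\delta^{2\delta}\one_{\{\varrho>\psi(t,x)\}}\,e^{-\Gamma(t',\varrho)}\dd\varrho
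\]
is $1$-Lipschitz in $x$. Indeed, it is Lipschitz, and \eqref{liploc} together with $\Gamma(t',\cdot)\ge\Gamma(t,\cdot)$ bounds its pointwise Lipschitz constant by $1$.

\begin{lemma}\label{lem-spheres}
For $K$ large and $c_0$ small, $\int_\delta^{2\delta}e^{-\Gamma(b,\varrho)}\dd\varrho\ge\delta/2$.
\end{lemma}
\begin{proof}
Fix $t\in\mathcal G$, and let $J_y$ be the interval $\psi(t,B^y)\cap[\delta,2\delta]$. Then
\begin{equation}\label{osc}
\int_{J_y}e^{-\Gamma(t,\varrho)}\dd\varrho=\operatorname*{osc}_{B^y}\Psi_t(t,\cdot)\le4\ell(y).
\end{equation}
Suppose $\psi(t,x)=\varrho\in[\delta,2\delta]$. Then $B_{\ell(x)}(x)\subset B(t)$ by \eqref{confine}, and \eqref{swap} gives
\[
\beta(x)\lesssim\int_{B(t)}\one_{J_y}(\varrho)\,\ell(y)^{-d}|\nabla\bw(y)|\dd y.
\]
The right-hand side depends on $x$ only through $\varrho$, so it also bounds the maximum in the definition of $\Gamma$. Using \eqref{osc} and then \eqref{avg1}, we find for a.e.\ $t\in\mathcal G$ that
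\[
-\frac{\mathrm d}{\mathrm dt}\int_\delta^{2\delta}e^{-\Gamma(t,\varrho)}\dd\varrho\le\delta\|\nabla\bv\|_\infty+C\int_{B(t)}\ell^{1-d}|\nabla\bw|\dd y\le\Big(1+\frac C{KE}\Big)\delta e(t).
\]
The derivative vanishes a.e.\ outside $\mathcal G$, and $\Gamma(a,\cdot)=0$. Integrating in time gives the lower bound $(1-c_0-C/K)\delta\ge\delta/2$.
\end{proof}

\subsection{Conclusion}

Now fix $K$ and $c_0$, and let $\phi:=\delta^{-1}\Psi_b$. This function is Lipschitz in $(t,x)$, takes values in $[0,1]$, and satisfies $|\nabla\phi|\le\delta^{-1}$. By \eqref{confine}, $\phi(t)$ is supported in the closed ball of radius $3\delta$ about $z(t)$, so we may regard it as a function on $\T$. By Lemma~\ref{lem-spheres}, $\phi(a)\ge\frac12$ on $B_\delta(z(a))$.

Since $\phi$ is constant along $Y$, we have $\partial_t\phi+\bu\cdot\nabla\phi=(\bu-\one_{\mathcal G}\bar\bu)\cdot\nabla\phi$ a.e. Hence \eqref{avg3} and \eqref{badtimes} give
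\[
\int_a^b\int_{\T}\bar\rho\,|\partial_t\phi+\bu\cdot\nabla\phi|\lesssim E^{d'-1}\delta^d\int_a^be\dd t+E^{d'}\delta^d\lesssim E^{d'}\delta^d.
\]
This proves Proposition~\ref{prop-test}. \qed

\section{Proof of Proposition~\ref{prop-jump}}\label{sec-jump}

Let $(\rho^-,\rho^+)$ be the jump in $I$. We may assume $\rho^-\ne\rho^+$, since otherwise we simply delete the window. For a parameter $\tau\le|I|/5$, let $J_1,\dots,J_5$ be consecutive intervals of length $\tau$, with $J_3$ centred at $t_I$. Let $\zeta$ be a smooth function increasing from $0$ to $1$, with $\dot\zeta\le2/\tau$ and with $\dot\zeta$ supported in the interior of $J_3$.

In each case we construct an exact solution $(\rho^1,\bu^1)$ on $J_3$, with $\bu^1=0$ at all other times. We denote its initial and final densities by $\rho^{\rm in}$ and $\rho^{\rm out}$. These are then connected to $\rho^-$ and $\rho^+$ by jumps in the neighbouring intervals, so that $\rho^1=\rho$ outside $J_1\cup\dots\cup J_5$.

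\subsection{Signed solutions: case (A)}

We may assume $\eta<|\rho^+-\rho^-|_*$.

\medskip\noindent{\bf Discretization.} By Kantorovich--Rubinstein duality there is a finite measure $\pi\ge0$ on $\T\times\T$ with
\[
\rho^+-\rho^-=\int(\delta_y-\delta_x)\dd\pi(x,y),\qquad\int\dist(x,y)\dd\pi\le E.
\]
Approximate $\pi$ weakly by finite sums of Dirac masses of equal weight $m$, and join each pair of points by a shortest segment. After a small perturbation the segments have pairwise non-parallel directions, so they meet in finitely many points. Delete short pieces around these points; deleting a piece of length $l$ changes the associated measure by at most $ml$ in $|\cdot|_*$. We obtain finitely many disjoint closed segments $S_i$, from $x_i$ to $y_i$, with directions $\be^i$ and lengths $l_i>0$, such that
\begin{equation}\label{disc}
|\rho^+-\rho^--\nu|_*\le\frac\eta4,\qquad mL\le2E,\qquad\text{where }\nu:=m\sum\nolimits_i(\delta_{y_i}-\delta_{x_i}),\quad L:=\sum\nolimits_il_i.
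\end{equation}

\noindent{\bf Construction.} Let $K:=24E/\eta$ and $h:=K\varepsilon$. The only remaining free parameter is $\varepsilon\to0$. We take it so small that $h<\min_il_i$ and the $4\varepsilon$-neighbourhoods of the segments are embedded and disjoint. Let $\bW_i$ be the field of Lemma~\ref{lem-block}(i) for $S_i$. In orthonormal coordinates $(\xi_1,\xi')$ in which $S_i=[0,l_i]\times\{0\}$ and $x_i=0$, put
\[
P_i:=\{0<\xi_1<l_i-h,\ |\xi'|<\varepsilon\}.
\]
Let $P_i'$ be the translate of $P_i$ by $3\varepsilon$ in the direction of the second coordinate. Define $\alpha$ by $\alpha h\,|\{|\xi'|<\varepsilon\}|=m$. On $J_3$ set
\[
\bu^1:=h\dot\zeta(t)\sum\nolimits_i\bW_i,\qquad\rho^1(t):=\rho^-\circ\Phi_t^{-1}+\alpha\sum\nolimits_i\big(\one_{P_i+h\zeta(t)\be^i}-\one_{P_i'}\big),
\]
where $\Phi$ is the flow of $\bu^1$ from the beginning of $J_3$. This flow translates $P_i$ rigidly and fixes $P_i'$. So $\rho^1$ is an exact solution of mean $1$.

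\medskip\noindent{\bf The new jumps.} Moving $P_i'$ onto $P_i$ gives
\[
|\rho^{\rm in}-\rho^-|_*\le3\varepsilon\alpha\sum\nolimits_i|P_i|\le\frac{3mL}K\le\frac\eta4.
\]
The function $\alpha(\one_{P_i+h\be^i}-\one_{P_i})$ consists of a mass $m$ within distance $h+\varepsilon$ of $y_i$ and a mass $-m$ within that distance of $x_i$. Moreover $\rho^-\circ\Phi_t^{-1}-\rho^-$ is bounded by $2\|\rho^-\|_\infty$ and vanishes outside a set of measure $\lesssim L\varepsilon^{d-1}$. Therefore $|\rho^{\rm out}-\rho^{\rm in}-\nu|_*\to0$ as $\varepsilon\to0$. With \eqref{disc}, this gives $|\rho^+-\rho^{\rm out}|_*\le\eta$ for small $\varepsilon$. We place the jump $(\rho^-,\rho^{\rm in})$ in the window $J_2$ and the jump $(\rho^{\rm out},\rho^+)$ in the window $J_4$.

\medskip\noindent{\bf Estimates.} Since $s<\infty$, we can define $\tau$ by
\[
\tau^{1/s}\alpha\,(L\varepsilon^{d-1})^{1/p}=E^{1/2}.
\]
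As $\alpha$ is a fixed multiple of $\varepsilon^{-d}$ and $d-\frac{d-1}p=\frac{d\theta}q$, the number $\tau$ is a fixed multiple of $\varepsilon^{sd\theta/q}$. In particular $\tau\to0$. For small $\varepsilon$,
\begin{align*}
\|\rho^1-\rho\|_{L^s(I;L^p)}&\lesssim\tau^{1/s}\big(\|\rho^-\|_\infty+\|\rho^+\|_\infty+\alpha(L\varepsilon^{d-1})^{1/p}\big)\lesssim E^{1/2},\\
\|\bu^1\|_{L^{s'}(I;L^{p'})}&\lesssim\tau^{-1/s}h\,(L\varepsilon^{d-1})^{1/p'}=E^{-1/2}\alpha h\varepsilon^{d-1}L\lesssim E^{-1/2}mL\lesssim E^{1/2},\\
\|\bu^1\|_{L^r(I;W^{1,q})}&\lesssim\tau^{-1/r'}K(L\varepsilon^{d-1})^{1/q}=C'\varepsilon^{\frac{d-1}q\left(1-\frac{\theta d's}{r'}\right)},
\end{align*}
where $C'$ does not depend on $\varepsilon$. The last exponent is positive exactly because \eqref{T} fails. So the last norm is at most $\eta$ for small $\varepsilon$.

\subsection{Nonnegative solutions: cases (B) and (C)}

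\noindent{\bf Construction.} Let $F$ be as in \eqref{type}. Subdivide its cubes into equal dyadic subcubes of side at most $\eta$, so small that each has mass at most $\mu/6$ for both $\rho^-$ and $\rho^+$. For each cube $Q$ of $F$ with positive mass, and each ordered pair $i=(Q',Q'')$ of its subcubes, put
\[
m_i:=\frac{\int_{Q'}\rho^-\int_{Q''}\rho^+}{\int_Q\rho^-}.
\]
Discard the pairs with $m_i=0$. For the others, choose distinct points $x_i$ and $y_i$ in the interiors of $Q'$ and $Q''$, and let $z_i(t):=x_i+\zeta(t)(y_i-x_i)$. This path stays in the interior of $Q$. As $d\ge2$, a generic choice makes $x_i-x_j$ and $y_i-y_j$ linearly independent for all $i\ne j$. Then $|z_i(t)-z_j(t)|$ has a positive lower bound independent of $t$ and $\tau$.

Given $\Lambda\ge2$ and a large number $\alpha$, define $\varepsilon_i$ by $\alpha|B_{\varepsilon_i}|=m_i$. Let $\bW_i$ be the field of Lemma~\ref{lem-block}(ii) with parameters $\varepsilon_i,\Lambda$ and direction $(y_i-x_i)/|y_i-x_i|$. On $J_3$ set
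\[
\bu^1(t,x):=\dot\zeta(t)\sum\nolimits_i|y_i-x_i|\,\bW_i(x-z_i(t)),\qquad\rho^1(t):=\rho^-\one_{\T\setminus F}+\alpha\sum\nolimits_i\one_{B_{\varepsilon_i}(z_i(t))}.
\]
For fixed $\Lambda$ and large $\alpha$, the balls $B_{\Lambda\varepsilon_i}(z_i(t))$ are disjoint and lie inside their cubes $Q$. Also $B_{\varepsilon_i}(x_i)\subset Q'$ and $B_{\varepsilon_i}(y_i)\subset Q''$. Since $\bu^1=\dot z_i$ on $B_{\varepsilon_i}(z_i)$ and $\bu^1=0$ outside $F$, the function $\rho^1$ is an exact nonnegative solution. As $|y_i-x_i|\le\sqrt d\,E$ and $\sum_im_i\le1$, we have
\begin{equation}\label{ubound}
|\bu^1|\lesssim E/\tau,\qquad|\operatorname{supp}\bu^1(t)|\le\Lambda^d/\alpha.
\end{equation}

\noindent{\bf The new jumps.} By the choice of $m_i$, the functions $\rho^{\rm in}$ and $\rho^-$ have equal mass on every subcube, and so do $\rho^{\rm out}$ and $\rho^+$. Split the subcubes into two families, each of $\rho^-$-mass at most $\frac23\mu$. This is possible because each subcube has mass at most $\mu/6$: add subcubes to the first family until it contains half of the mass of $F$. In the window $J_1$, replace $\rho^-$ by $\rho^{\rm in}$ on the first family; in $J_2$, do so on the second. Pass from $\rho^{\rm out}$ to $\rho^+$ in the same way in $J_4$ and $J_5$. All four jumps have type $(\eta,\frac23\mu)$, and $\rho^1\ge0$.

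\medskip\noindent{\bf Estimates in case (B).} Take $\Lambda=2$ and define $\tau$ by $\tau^{1/s}\alpha^{1/p'}=E^{1/2}$. Since $p>1$, we have $\tau\to0$ as $\alpha\to\infty$. The balls carry density $\alpha$ and total mass at most $1$. Using this, \eqref{ubound} and $|\nabla\bW_i|\lesssim\varepsilon_i^{-1}$, we obtain for large $\alpha$
\begin{align*}
\|\rho^1-\rho\|_{L^s(I;L^p)}&\lesssim\tau^{1/s}\big(\|\rho^-\|_\infty+\|\rho^+\|_\infty+\alpha^{1/p'}\big)\lesssim E^{1/2},\\
\|\bu^1\|_{L^{s'}(I;L^{p'})}&\lesssim E\tau^{-1/s}\alpha^{-1/p'}=E^{1/2},\\
\|\bu^1\|_{L^r(I;W^{1,q})}&\le C'\tau^{-1/r'}\alpha^{\frac1d-\frac1q}=C''\alpha^{\frac1{p'}\left(\frac s{r'}-\kappa\right)},
\end{align*}
where $C',C''$ do not depend on $\alpha$. The last exponent is negative exactly because \eqref{Tplus} fails. So the last norm is at most $\eta$ for large $\alpha$.

\medskip\noindent{\bf Estimates in case (C).} Take $\tau=|I|/5$. At each time, $\rho^1$ and $\rho$ are nonnegative, agree outside $F$, and have mass at most $\mu$ in $F$. Hence $\|\rho^1(t)-\rho(t)\|_1\le2\mu$. The bound on $\sup|\bu^1|$ is \eqref{ubound}. By Lemma~\ref{lem-block}(ii),
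\[
\sup_t\|\bu^1(t)\|_{W^{1,d}}\le C'\big((\log\Lambda)^{-1/d'}+\Lambda\alpha^{-1/d}\big),
\]
with $C'$ independent of $\Lambda$ and $\alpha$. We choose first $\Lambda$ and then $\alpha$ large, making this at most $\eta$. The proof of Proposition~\ref{prop-jump} is complete. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec-positive}

If \eqref{S} fails, the examples used in Sec.~\ref{sec-main} are nonnegative. If \eqref{S} holds and \eqref{Tplus} fails, we apply Theorem~\ref{thm-non} in case (B). This proves necessity.

Now assume \eqref{S} and \eqref{Tplus}. If $q=\infty$ or $\theta=1$, then \eqref{Tplus} is the same as \eqref{T}, and Theorem~\ref{thm1} applies. So let $1<\theta<\infty$, whence $1<q<\infty$. We use the logarithmic functional of \cite{CD08}. For $q\ne d$ the argument is that of \cite{CC21,BCD21}, with the time dependence kept explicit. The case $q=d$ needs a further idea.

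Let $\rho\ge0$ be a solution in the class \eqref{class}, and let $\mathsf P$ be the measure from Sec.~\ref{subsec-flows}. Fix $n\ge1$ and let $\mathsf P_n$ be the restriction of $\mathsf P$ to the curves with $\rho_0(\gamma(0))\le n$. From now on, constants may also depend on $n$ and on the conserved mass $\|\rho_0\|_1$. Let $\pi_t$ be the image of $\mathsf P_n$ under $\gamma\mapsto(X_t(\gamma(0)),\gamma(t))$. For a.e.\ $t$, its first marginal has density at most $n$, and its second has density at most $\rho(t)$. For every $t$ and $0<\delta<\frac12$,
\[
\int\log\Big(1+\frac{\dist(X_t(\gamma(0)),\gamma(t))}\delta\Big)\dd\mathsf P_n\le\mathcal D_\delta:=\int_0^T\!\!\int\frac{|\bu(\tau,x)-\bu(\tau,y)|}{\delta+\dist(x,y)}\dd\pi_\tau(x,y)\dd\tau.
\]
It suffices to prove that $\mathcal D_\delta=o(|\log\delta|)$. Indeed, this forces $\gamma(t)=X_t(\gamma(0))$ for $\mathsf P_n$-a.e.\ $\gamma$. Letting $n\to\infty$ then shows that $\rho(t)\dd x$ is the image of $\rho_0\dd x$ under $X_t$, which proves uniqueness.

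Fix a time, and put $N:=M|\nabla\bu|$ and $N_q:=(M|\nabla\bu|^q)^{1/q}$. Then $\|N\|_q\lesssim D$, and the weak type bound gives $\|N_q\|_c\lesssim D$ for each $c<q$. Both marginals of $\pi_t$ are absolutely continuous, so we may assume that $x\ne y$ are Lebesgue points of $\bu$. Choose lifts with $R:=|x-y|=\dist(x,y)$.

By \eqref{Lusin}, $|\bu(x)-\bu_{B_R(y)}|\lesssim RN(x)$, which contributes $\lesssim\int_0^TD\dd t$ to $\mathcal D_\delta$. It remains to treat $\Delta:=|\bu(y)-\bu_{B_R(y)}|$. By \eqref{Poin} and the inclusion $B_R(y)\subset B_{2R}(x)$,
\begin{equation}\label{Delta}
\Delta\lesssim\mathcal I_R(y):=\int_{B_R(y)}\frac{|\nabla\bu(\xi)|}{|y-\xi|^{d-1}}\dd\xi,\qquad\|\nabla\bu\|_{L^q(B_R(y))}\lesssim R^{d/q}N_q(x).
\end{equation}

\noindent{\bf The case $q>d$.} H\"older's inequality in \eqref{Delta} gives $\Delta\lesssim RN_q(x)$. Hence $\mathcal D_\delta\lesssim\int_0^TD\dd t$.

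\medskip\noindent{\bf The case $q<d$.} By \eqref{Hed} and \eqref{Delta}, $\Delta\lesssim RN_q(x)^{q/d}N(y)^{1-q/d}$. We have $(1-\frac qd)/\kappa=q/p'$. Moreover $\theta>1$ means $\kappa<1/d'$, so that $\frac q{d(1-\kappa)}<q$. H\"older's inequality with respect to $\pi_t$ therefore gives
\[
\int\frac\Delta R\dd\pi_t\lesssim\Big(\int N_q^{\frac q{d(1-\kappa)}}\dd x\Big)^{1-\kappa}\Big(\int\rho N^{q/p'}\dd y\Big)^\kappa\lesssim D^{q/d}A^\kappa D^{1-q/d}=DA^\kappa.
\]
This is integrable in time by \eqref{Tplus}, so $\mathcal D_\delta$ is bounded.

\medskip\noindent{\bf The case $q=d$.} Here $p>1$. Let $c:=\max\{p',d\}<\infty$ and define two radii, depending on time, by
\[
a^d:=\delta^cA^{-p'},\qquad b^d:=(\delta A)^{-p'}.
\]
Their ratio $b/a=\delta^{-(c+p')/d}$ does not depend on time. We claim that
\begin{equation}\label{critical}
\Delta\lesssim\mathcal I_a(y)+|\log\delta|^{1/d'}RN_d(x)+\delta A\|\bu\|_{p'}.
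\end{equation}
For $l\le\min\{b,R\}$, H\"older's inequality on the set $a\le|\xi-y|\le l$ and \eqref{Delta} give
\[
\mathcal I_l(y)\le\mathcal I_a(y)+C(\log(b/a))^{1/d'}RN_d(x).
\]
If $R\le b$, take $l=R$. If $R>b$, take $l=b$ to bound $|\bu(y)-\bu_{B_b(y)}|$, and use
\[
|\bu_{B_b(y)}|+|\bu_{B_R(y)}|\lesssim b^{-d/p'}\|\bu\|_{p'}=\delta A\|\bu\|_{p'}.
\]
This proves \eqref{critical}.

Since $d\le c<\infty$, Young's convolution inequality gives $\|\mathcal I_a\|_c\lesssim a^{d/c}D$. Interpolation between $L^1$ and $L^p$ gives $\|\rho\|_{c'}\lesssim A^{p'/c}$. Hence $\int\rho\,\mathcal I_a\dd y\lesssim\delta D$. Dividing \eqref{critical} by $\delta+R$ and integrating, we conclude that
\[
\mathcal D_\delta\lesssim|\log\delta|^{1/d'}\int_0^TD\dd t+\int_0^TA\|\bu\|_{p'}\dd t.
\]
The last integral is finite because $\bu\in L^{s'}_tL^{p'}_x$. Thus $\mathcal D_\delta=o(|\log\delta|)$, and Theorem~\ref{thm2} is proved. \qed

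\end{document}
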